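\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem1}{Theorem}
\newtheorem{corollary1}[theorem1]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sU}{\mathscr{U}}
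\newcommand{\sV}{\mathscr{V}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\pagestyle{headings}
\title{Proper proximality and $L^2$-rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every separable nonamenable $\mathrm{II}_1$ factor is properly proximal or $L^2$-rigid, and that the same alternative holds for countable nonamenable groups. No exactness or approximation property is assumed. In particular, the von Neumann algebra of a nonamenable inner amenable group is $L^2$-rigid in the sense of Peterson, which settles a problem left open by Hayes and Kunnawalkam Elayavalli. The rigidity is quantitative, with a modulus which does not depend on the derivation. The proof associates to a closable derivation a connection on a module of vectors at infinity, and combines a maximum principle for this connection with a spectral gap argument. We also disprove the conjecture of Hayes and Kunnawalkam Elayavalli on inner amenable $C^*$-probability spaces, by exhibiting a simple monotracial one which generates $\mathrm{L}\F_2$.
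\end{abstract}
\maketitle

\section*{Introduction}

\subsection{$L^2$-rigidity} Let $(N,\tau)$ be a tracial von Neumann algebra and let $\delta$ be a real closable derivation from a weakly dense $*$-subalgebra of $N$ into $(L^2N\otimes L^2N)^{\oplus\infty}$ (see \S\ref{sec:resolvents}). The resolvents $R_t=(1+t\delta^*\bar\delta)^{-1}$ are completely positive maps on $N$ which converge pointwise to the identity as $t\to 0$, and the family $(R_t)_{t>0}$ is called an {\bf $L^2$-deformation} of $N$. A tracial von Neumann algebra $M$ is {\bf $L^2$-rigid} if, for every trace preserving inclusion $M\subseteq N$, every $L^2$-deformation of $N$ converges in $\|\cdot\|_2$ uniformly on the unit ball of $M$. This notion is due to Peterson \cite{Pe09}.\footnote{We use the original definition from \cite{Pe09} throughout, and not the formally stronger variant in \cite{PS12}.} He proved that a nonamenable $\mathrm{II}_1$ factor is $L^2$-rigid if it has property Gamma or is not prime. On the other hand, free products of diffuse algebras are not $L^2$-rigid, and neither are the algebras of groups with positive first $\ell^2$-Betti number.

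\subsection{Proper proximality} A second way to rule out asymptotic commutation is through dynamics at infinity. A countable group $G$ is {\bf properly proximal} if there is no left invariant state on the algebra of right invariant elements of $\ell^\infty(G)/c_0(G)$. This property was introduced by Boutonnet, Ioana, and Peterson \cite{BIP21}, and extended to von Neumann algebras by Ding, Kunnawalkam Elayavalli, and Peterson \cite{DKP23} as follows. Let $\mathbb{K}^{\infty,1}$ be the closure in $\B(L^2M)$ of the compact operators for the norm $\sup\{|\ip{Ta}{b}| : a,b\in M,\ \|a\|,\|b\|\leq 1\}$. Let $\mathbb{S}(M)$ consist of the operators which commute modulo $\mathbb{K}^{\infty,1}$ with all right multiplications. Then $M$ is {\bf properly proximal} if $\mathbb{S}(M)$ carries no $M$-central state which is normal on $M$.

Our main result is that the failure of $L^2$-rigidity always produces this kind of dynamics, unless the algebra is amenable.

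\begin{theorem1}\label{thm:factor}
Let $M$ be a separable nonamenable $\mathrm{II}_1$ factor. If $M$ is not properly proximal then $M$ is $L^2$-rigid.
\end{theorem1}

For group algebras factoriality is not needed.

\begin{theorem1}\label{thm:group}
Let $G$ be a countable nonamenable group. If $G$ is not properly proximal then $\mathrm{L}G$ is $L^2$-rigid.
\end{theorem1}

Factors with property Gamma are not properly proximal \cite{DKP23}, so Theorem \ref{thm:factor} extends Peterson's theorem about them. In the contrapositive direction, proper proximality was known for several particular sources of derivations, including proper cocycles into nonamenable representations \cite{BIP21} and free products \cite{DKP23}. The closest earlier result is Ding's theorem \cite{Di24} that exact groups with positive first $\ell^2$-Betti number are properly proximal. In Theorems \ref{thm:factor} and \ref{thm:group} the derivation is arbitrary: it need not come from a cocycle, and its domain may meet $M$ only in the scalars.

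\begin{example}
The two properties are not exclusive. The group $\F_2\times\F_2$ is properly proximal \cite{BIP21}, and its factor is $L^2$-rigid because it is not prime. Nonamenability cannot be dropped. The hyperfinite $\mathrm{II}_1$ factor is not properly proximal, and it is not $L^2$-rigid either, since it embeds in $\mathrm{L}\F_2$, which has an $L^2$-deformation by compact operators.
\end{example}

A finite subset $S$ of a $\mathrm{II}_1$ factor $M$ is a {\bf nonamenability set} if there is a constant $K$ with $\|\xi\|\leq K\sum_{s\in S}\|s\xi-\xi s\|$ for all $\xi\in L^2M\otimes L^2M$.

\begin{corollary1}\label{cor:Fisher}
Let $M$ be a separable $\mathrm{II}_1$ factor which admits an unbounded real closable derivation into $(L^2M\otimes L^2M)^{\oplus\infty}$ whose domain contains a nonamenability set. Then $M$ is properly proximal. In particular, any $n\geq 3$ self-adjoint variables with finite free Fisher information generate a properly proximal factor.
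\end{corollary1}

\begin{proof}[Proof of Corollary \ref{cor:Fisher}]
Dabrowski and Ioana \cite[Theorem 1.1]{DI16} show that such a factor is not $L^2$-rigid, so Theorem \ref{thm:factor} applies. If $X_1,\dots,X_n$ have finite free Fisher information then $M=W^*(X_1,\dots,X_n)$ and $Q=W^*(X_1,\dots,X_{n-1})$ are nonamenable $\mathrm{II}_1$ factors \cite{Da10}, and the free difference quotient in $X_n$ is real and closable \cite{Vo98}. Its closure vanishes on $Q$, which contains a nonamenability set by \cite{Co76}. If this derivation were bounded it would be implemented by a $Q$-central vector of $L^2M\otimes L^2M$, and the only such vector is $0$.
\end{proof}

\subsection{Inner amenability} A countable group is {\bf inner amenable} if it carries a conjugation invariant mean which vanishes on finite sets. For ICC groups this is implied by property Gamma of the group factor \cite{Ef75}, but it is strictly weaker \cite{Va12}. Several consequences of property Gamma have been extended to nonamenable inner amenable groups $G$. The Bernoulli shift of $G$ is cocycle superrigid, by a theorem of Ioana and Tucker-Drob \cite{TD20}. The algebra $\mathrm{L}G$ is not properly proximal \cite{DKP23}, and Drimbe \cite{Dr23} has proved its rigidity with respect to a class of $s$-malleable deformations. Hayes and Kunnawalkam Elayavalli \cite{HK26} point out that it has remained open whether $\mathrm{L}G$ is $L^2$-rigid. Theorem \ref{thm:group} gives a positive answer.

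\begin{corollary1}\label{cor:inner}
Let $G$ be a nonamenable inner amenable group, or more generally a countable group which is measure equivalent to one. Then $\mathrm{L}G$ is $L^2$-rigid.
\end{corollary1}

\begin{proof}[Proof of Corollary \ref{cor:inner}]
Inner amenable groups are not properly proximal \cite{BIP21}, and both amenability and proper proximality are invariants of measure equivalence \cite{IPR24}.
\end{proof}

\subsection{A uniform estimate}\label{sec:introestimate} Theorems \ref{thm:factor} and \ref{thm:group} follow from a single inequality. Let $(M,\tau)$ be a separable tracial von Neumann algebra, let $\B=\B(L^2M)$, and let $\rho(a)\in\B$ denote right multiplication by $a\in M$. For $\mu\in\B^*$ and unitaries $u,v\in\sU(M)$ put
\[
(u\cdot\mu)(T)=\mu(u^*Tu),\qquad (\mu\cdot v)(T)=\mu(\rho(v)^*T\rho(v)).
\]
Let $\sV$ be the linear span of $\{\nu\cdot v-\nu : \nu\in\B^*,\ v\in\sU(M)\}$. A state on $\B$ is {\bf binormal} if its restrictions to $M$ and to $\rho(M)$ are normal.

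\begin{definition}
A subgroup $\Gamma$ of $\sU(M)$ satisfies the {\bf boundary Reiter condition} if for every finite $F\subseteq\Gamma$ and $\epsilon>0$ there is a binormal state $\mu$ on $\B$, vanishing on the compact operators, such that $\|\mu_{|M}-\tau\|<\epsilon$ and $\mathrm{dist}(u\cdot\mu-\mu,\sV)<\epsilon$ for all $u\in F$.
\end{definition}

Informally, left translates of $\mu$ can be obtained by cutting $\mu$ into pieces and translating the pieces on the right. For a finite nonempty set $S\subseteq\sU(M)$ put
\[
\kappa(S)=\Big\|\frac{1}{|S|}\sum_{s\in S}s\otimes\bar s\,\Big\|_{\min}^{1/2}.
\]

\begin{theorem1}\label{thm:estimate}
Suppose that $\Gamma\leq\sU(M)$ satisfies the boundary Reiter condition, and let $S\subseteq\Gamma$ be a finite set with $\kappa(S)<1$. Let $(R_t)_{t>0}$ be an $L^2$-deformation of a tracial von Neumann algebra containing $(M,\tau)$. Then for all $t>0$ and all $a$ in the unit ball of $\Gamma''$,
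\[
\|a-R_t(a)\|_2\ \leq\ \frac{12}{1-\kappa(S)}\,\max_{s\in S}\|s-R_t(s)\|_2^{1/4}.
\]
\end{theorem1}

The proof has the two stages familiar from the arguments of Popa \cite{Po08} and Peterson \cite{Pe09}. Spectral gap shows that the deformation is small on an almost invariant object, and mixing then transfers this to $\Gamma$. Ioana and Tucker-Drob \cite{TD20} carried this out for $s$-malleable deformations with a conjugation invariant mean as the object. Here the object is a weakly null sequence of rows $x$ over $M$ with $ux\approx xw_u$ for $u\in F$, where the $w_u$ are matrices over $M$. The difficulty is that these matrices depend on $F$, and the deformation need not be small on them. We deal with this by discarding the component of $\delta(x)$ which lies at the right end of $x$. What remains is a connection which commutes exactly with the right multiplications. Its resolvents satisfy a maximum principle, and this replaces the complete positivity of $R_t$.

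\subsection{Inner amenable $C^*$-probability spaces} Following \cite{HK26}, a unital $C^*$-algebra $A$ with a faithful tracial state $\tau$ is {\bf inner amenable} if there are unit vectors $\xi_n\in L^2(A,\tau)\ominus\C1$ with $\|a\xi_n-\xi_na\|_2\to 0$ for all $a\in A$. It is conjectured in \cite{HK26} that the von Neumann algebra generated by such a space has $1$-bounded entropy $h\leq 0$. Since $h(\mathrm{L}\F_2)=\infty$ \cite{Hay18}, the next result disproves this. It also shows that Corollary \ref{cor:inner} has no analogue for this notion.

\begin{theorem1}\label{thm:Cstar}
The factor $\mathrm{L}\F_2$ contains a weakly dense, separable, simple, unital $C^*$-subalgebra which has a unique tracial state and is inner amenable.
\end{theorem1}

\tableofcontents

\section{Derivations and rows}

\subsection{Resolvents}\label{sec:resolvents} Inner products are linear in the first variable. Fix a tracial von Neumann algebra $(N,\tau)$ and a closable derivation $\delta$ from a weakly dense $*$-subalgebra of $N$ into $(L^2N\otimes L^2N)^{\oplus\infty}$. Let $\cH$ be the closed sub-bimodule generated by the range of $\delta$. We assume that $\delta$ is {\bf real}, meaning that there is an antiunitary involution $\cJ$ of $\cH$ with $\cJ(a\delta(x)b)=b^*\delta(x^*)a^*$. From now on $\delta$ denotes the closure, and $D=N\cap\dom(\delta)$.

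We use the following facts from \cite{Sa90,DL92}; see also \cite{Pe09}. The space $D$ is a $*$-algebra on which $\delta$ is a derivation, and $\cJ\delta(a)=\delta(a^*)$ for $a\in D$. Each $R_t=(1+t\delta^*\delta)^{-1}$ restricts to a normal, unital, trace preserving, completely positive map on $N$, with range in $D$.

For $a\in N$ and $t>0$ define $\ell_t(a)\geq 0$ by
\begin{equation}\label{eqn:ell}
\ell_t(a)^2=\ip{(1-R_t)a}{a}=\min\{\|a-b\|_2^2+t\|\delta(b)\|^2 : b\in\dom(\delta)\}.
\end{equation}
The minimum is attained at $b=R_t(a)$. Thus $\|a-R_t(a)\|_2\leq\ell_t(a)$, and for a unitary $u$ we have $\ell_t(u)^2\leq\min(1,\|u-R_t(u)\|_2)$. The next lemma is a standard convexity argument.

\begin{lemma}\label{lem:convex}
Let $\Gamma\leq\sU(N)$ and suppose that $\ell_t(g)\leq\beta$ for all $g\in\Gamma$. Then $\ell_t(a)\leq 2\beta$ for all $a$ in the unit ball of $\Gamma''$.
\end{lemma}

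\begin{proof}
Let $\xi$ be the cyclic vector of the $N$-bimodule associated with $R_t$, so that $\ip{a\xi b}{\xi}=\tau(R_t(a)b)$ and $\|a\xi-\xi a\|=\sqrt2\,\ell_t(a)$. The vector $\xi_0$ of least norm in the closed convex hull of $\{g\xi g^* : g\in\Gamma\}$ commutes with $\Gamma$, hence with $\Gamma''$, and $\|\xi-\xi_0\|\leq\sqrt2\beta$. Therefore $\|a\xi-\xi a\|\leq 2\sqrt2\beta\|a\|$ for $a\in\Gamma''$.
\end{proof}

\subsection{Rows}\label{sec:rows} We regard elements of $N^d$, $(L^2N)^d$, and $\cH^d$ as rows, so that $N$ acts on the left and $\mathrm{M}_d(N)=N\otimes\mathrm{M}_d(\C)$ acts on the right. The maps $\delta$ and $R_t$ are applied entrywise. For $y\in N^d$ put
\[
\|y\|_2=\Big(\sum_i\|y_i\|_2^2\Big)^{1/2},\qquad \|y\|_r=\Big\|\sum_iy_iy_i^*\Big\|^{1/2},\qquad \|y\|_c=\Big\|\sum_iy_i^*y_i\Big\|^{1/2}.
\]
By the Kadison--Schwarz inequality $R_t$ increases none of these norms. If $a\in N$ and $c\in\mathrm{M}_d(\C)$ then, for each of the three norms, left multiplication by $a$ is bounded by $\|a\|$ and right multiplication by $a\otimes c$ is bounded by $\|a\|\|c\|$. For a vector $\theta$ in any Hilbert $N$-bimodule, the rows $\theta y=(\theta y_i)_i$ and $y\theta=(y_i\theta)_i$ satisfy
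\begin{equation}\label{eqn:rowbounds}
\|\theta y\|\leq\|\theta\|\,\|y\|_r,\qquad \|y\theta\|\leq\|y\|_c\,\|\theta\|.
\end{equation}
For $y\in D^d$ and $a\in D$ the Leibniz rule reads
\begin{equation}\label{eqn:Leibniz}
\delta(ay)=a\delta(y)+\delta(a)y,\qquad \delta(y(a\otimes c))=\delta(y)(a\otimes c)+(yc)\delta(a).
\end{equation}

\begin{definition}
Fix a sequence $(d_n)$ of positive integers. A sequence of rows $y_n\in N^{d_n}$ is {\bf remote} if $\sup_n\|y_n\|_r$ and $\sup_n\|y_n\|_c$ are finite and $\sum_i|\tau(ay_{n,i})|^2\to 0$ for every $a\in N$. A sequence of matrices $w_n\in\mathrm{M}_{d_n}(N)$ is {\bf tame} if it can be written as
\[
w_n=\sum_{j=1}^k a_j\otimes c_{j,n},
\]
where $k$ and $a_1,\dots,a_k\in N$ do not depend on $n$, and the scalar matrices $c_{j,n}$ are uniformly bounded. It is {\bf smooth} if in addition the $a_j$ can be taken in $D$.
\end{definition}

The tame sequences form a $*$-algebra, as do the smooth ones. The remote sequences form a vector space which is invariant under $R_t$, under left multiplication by $N$, and under right multiplication by tame sequences.

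The assumption that $\cH$ lies in a multiple of the coarse bimodule will be used only through the next two lemmas.

\begin{lemma}\label{lem:mixing}
If $(y_n)$ and $(z_n)$ are remote and $\theta,\theta'\in\cH$, then $\ip{\theta y_n}{z_n\theta'}\to 0$.
\end{lemma}

\begin{proof}
By \eqref{eqn:rowbounds} it is enough to consider $\theta=a\otimes b$ and $\theta'=a'\otimes b'$ in $L^2N\otimes L^2N$, with $a,b,a',b'\in N$. The inner product is then $\sum_i\ip{a}{z_{n,i}a'}\ip{by_{n,i}}{b'}$, which tends to $0$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $S\subseteq\sU(N)$ be finite and let $w_s\in\mathrm{M}_d(N)$, $s\in S$, be contractions. Then the operator $\xi\mapsto\frac{1}{|S|}\sum_{s\in S}R_t(s)\xi w_s$ on $\cH^d$ has norm at most $\kappa(S)$.
\end{lemma}

\begin{proof}
The space $\cH^d$ is contained in $(L^2N)^{\oplus\infty}\otimes(L^2N)^d$, with the left action on the first tensor factor and the right action on the second. Let $T_s$ be right multiplication by $w_s$ on $(L^2N)^d$. Since $R_t$ is completely contractive, the norm in question is at most $\frac{1}{|S|}\|\sum_s s\otimes T_s\|_{\min}$. Now apply Haagerup's inequality \cite[Lemma 2.4]{Ha85}, which states that $\|\sum_s s\otimes T_s\|^2\leq\|\sum_s s\otimes\bar s\|\,\|\sum_sT_s\otimes\overline{T_s}\|$.
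\end{proof}

\section{The boundary Reiter condition}

In this section $(M,\tau)$ is separable and we keep the notation of \S\ref{sec:introestimate}.

\subsection{Invariant states on the bidual} Let $p\in\B^{**}$ be the supremum of the supports of the binormal states. It commutes with $M$ and $\rho(M)$, and a state on $\B$ is binormal if and only if it is supported by $p$. Let $z\leq p$ be the central projection for which $z\B^{**}\cong\B$ is the bidual of the compact operators.

In \cite{DKP23} the space $\mathbb{S}(M)$ is given a bidual counterpart $\widetilde{\mathbb{S}}(M)$. It is the operator subsystem of $p\B^{**}p$ consisting of the elements which commute with $p\rho(M)$ modulo the weak${}^*$-closure of the compact operators. All we need to know about it is that it contains $z\B^{**}$ and the commutant of $p\rho(M)$ in $p\B^{**}p$. We use the following two characterizations.

\begin{theorem}[{\cite[Lemma 8.5]{DKP23}, \cite[Theorem 4.3]{BIP21}}]\label{thm:bidual}
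\
\begin{enumerate}
\item $M$ is properly proximal if and only if there is no $M$-central state on $\widetilde{\mathbb{S}}(M)$ which is normal on $M$.
\item A countable group $G$ is properly proximal if and only if there is no left invariant state on the algebra of right invariant elements of $(\ell^\infty(G)/c_0(G))^{**}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:Reiter}
\
\begin{enumerate}
\item If $M$ is a nonamenable $\mathrm{II}_1$ factor which is not properly proximal, then $\sU(M)$ satisfies the boundary Reiter condition.
\item If $G$ is a countable group which is not properly proximal, then $G\leq\sU(\mathrm{L}G)$ satisfies the boundary Reiter condition.
\end{enumerate}
\end{proposition}

\begin{proof}
Both parts are instances of Day's convexity argument.

(1): Let $\varphi$ be an $M$-central state on $\widetilde{\mathbb{S}}(M)$. Its restriction to $z\B^{**}\cong\B$ is zero, since otherwise $M$ would have a hypertrace. Put $q=p-z$. The annihilator $\sV^\perp$ is the commutant of $\rho(M)$ in $\B^{**}$, and it contains $M$ and $q$. The formula $\psi(T)=\varphi(qTq)$ defines an $M$-central state on $\sV^\perp$ with $\psi(q)=1$, and $\psi_{|M}=\tau$ by uniqueness of the trace.

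Extend $\psi$ to a state on $\B^{**}$ and write it as the weak${}^*$-limit of a net of states $\mu_\alpha\in\B^*$ supported by $q$. These states are binormal and vanish on the compact operators. For $u\in\sU(M)$ the net $u\cdot\mu_\alpha-\mu_\alpha$ converges weakly to $0$ in $\B^*/\overline{\sV}$, because the dual of this space is $\sV^\perp$. In addition, $\mu_{\alpha|M}\to\tau$ weakly in $M_*$. By Mazur's Theorem a suitable convex combination of the $\mu_\alpha$ has the required properties.

(2): Fix $F\subseteq G$ finite and $\epsilon>0$. The same argument, applied to a state as in Theorem \ref{thm:bidual}.(2), gives a mean $m$ on $G$ which vanishes on finite sets and has the following property: for $g\in F$, the functional $gm-m$ is at distance less than $\epsilon$ from the span of $\{\nu k-\nu : \nu\in\ell^\infty(G)^*,\ k\in G\}$. The conditional expectation $E:\B(\ell^2G)\to\ell^\infty(G)$ is equivariant for left and right translations, maps compact operators into $c_0(G)$, and restricts to the trace on $\mathrm{L}G$ and on $\rho(\mathrm{L}G)$. We may therefore take $\mu=m\circ E$.
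\end{proof}

\begin{remark}
For an inner amenable group Theorem \ref{thm:bidual} is not needed: a conjugation invariant mean $m$ satisfies $gm-m=mg-m$.
\end{remark}

\subsection{Almost invariant rows}

\begin{definition}\label{def:invariant}
Let $F\subseteq\sU(M)$ be finite and let $\epsilon>0$. A remote sequence of rows $(x_n)$ over $M$ is {\bf $(F,\epsilon)$-invariant} if
\begin{enumerate}
\item[(i)] $\|x_n\|_r\leq 1$ and $\|x_n\|_2\geq 1-\epsilon$ for all $n$;
\item[(ii)] for each $u\in F$ there is a tame sequence $(w_{u,n})_n$ of contractions such that $\|ux_n-x_nw_{u,n}\|_2\leq\epsilon$ for all $n$.
\end{enumerate}
\end{definition}

\begin{example}
Let $Q_n$ be finite subsets of a group $G$ with $|Q_n|\to\infty$, which are sufficiently invariant under conjugation by $F\subseteq G$. The rows $x_n=(|Q_n|^{-1/2}g)_{g\in Q_n}$ over $\mathrm{L}G$ are then $(F,\epsilon)$-invariant. One can take for $w_{u,n}$ the tensor product of $u$ with a partial permutation matrix.
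\end{example}

\begin{proposition}\label{prop:rows}
If $\Gamma\leq\sU(M)$ satisfies the boundary Reiter condition, then $(F,\epsilon)$-invariant sequences exist for all finite $F\subseteq\Gamma$ and all $\epsilon>0$.
\end{proposition}

We first record a way of cancelling a block which occurs on both sides of a linear equation between rows. The matrix $W(\lambda)$ below is the usual characteristic function of a unitary block matrix \cite{SF70}.

\begin{lemma}\label{lem:cancel}
Let $W=(W_{ij})_{i,j\in\{0,1\}}$ be a unitary block matrix over $M$, and suppose that $(\alpha,\beta)W=(\alpha',\beta)$ for some rows $\alpha,\alpha',\beta$ over $L^2M$. For $0<\lambda<1$ put
\[
W(\lambda)=W_{00}+\sum_{k\geq 0}\lambda^{k+1}W_{01}W_{11}^kW_{10}.
\]
Then $\|W(\lambda)\|\leq 1$ and $\|\alpha'-\alpha W(\lambda)\|_2^2\leq(1-\lambda)\|\beta\|_2^2$.
\end{lemma}

\begin{proof}
Let $\gamma=\lambda\alpha W_{01}(1-\lambda W_{11})^{-1}$. Then $(\alpha,\gamma)W=(\alpha W(\lambda),\lambda^{-1}\gamma)$, so $\|\alpha W(\lambda)\|_2\leq\|\alpha\|_2$. This computation is valid for every row $\alpha$, hence $W(\lambda)$ is a contraction. Subtracting it from the given equation yields $(0,\beta-\gamma)W=(\alpha'-\alpha W(\lambda),\beta-\lambda^{-1}\gamma)$. Therefore
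\[
\|\alpha'-\alpha W(\lambda)\|_2^2=2(\lambda^{-1}-1)\re\ip{\beta}{\gamma}-(\lambda^{-2}-1)\|\gamma\|_2^2\leq\frac{1-\lambda}{1+\lambda}\|\beta\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rows}]
Fix $F$ and $0<\epsilon<1$. We will construct an $(F,8\sqrt\epsilon)$-invariant sequence. For a row $x$ over $L^2M$ let $\mu_x(T)=\sum_i\ip{Tx_i}{x_i}$. The functionals $\mu_x$ are exactly the positive normal functionals on $\B$ of finite rank, and we have $u\cdot\mu_x=\mu_{ux}$ and $\mu_x\cdot v=\mu_{xv}$. If $x$ and $y$ have the same length and $\mu_x=\mu_y$, then $x=yc$ for a scalar unitary matrix $c$.

Let $\mu$ be given by the boundary Reiter condition. There are $v_1,\dots,v_r\in\sU(M)$ and $\nu_{u,j}\in\B^*$ such that
\begin{equation}\label{eqn:defect}
\Big\|u\cdot\mu-\mu-\sum_{j=1}^r(\nu_{u,j}\cdot v_j-\nu_{u,j})\Big\|<\epsilon\qquad(u\in F).
\end{equation}
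We may take the $\nu_{u,j}$ to be hermitian. Using the Jordan decomposition and the identity $-(\nu\cdot v-\nu)=(\nu\cdot v)\cdot v^*-\nu\cdot v$, we may then take them to be positive. Let $K=\max_{u\in F}\sum_j\|\nu_{u,j}\|$, and let $(P_n)$ be a sequence of finite rank projections increasing to $1\in\B$.

\begin{claim}\label{claim:normal}
For each $n\geq 1$ there are a normal state $\mu_n$ and positive normal functionals $\nu_{u,j,n}$, all of finite rank, which satisfy \eqref{eqn:defect} in place of $\mu$ and $\nu_{u,j}$, along with
\[
\sum_j\|\nu_{u,j,n}\|\leq K,\qquad \|(\mu_n-\mu)_{|M}\|+\|(\mu_n-\mu)_{|\rho(M)}\|+\mu_n(P_n)<1/n.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:normal}]
Let $\pi_u$ be the functional inside the norm in \eqref{eqn:defect}. Approximate $\mu$, $\nu_{u,j}$, and $\pi_u$ in the weak${}^*$-topology by nets of normal functionals $\mu_\alpha$, $\nu_{u,j,\alpha}$, and $\pi_{u,\alpha}$ of no larger norm, where $\mu_\alpha$ is a state and $\nu_{u,j,\alpha}\geq 0$. Then
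\[
u\cdot\mu_\alpha-\mu_\alpha-\sum_j(\nu_{u,j,\alpha}\cdot v_j-\nu_{u,j,\alpha})-\pi_{u,\alpha}\longrightarrow 0
\]
weakly in $\B_*$. Since $\mu$ is binormal, the restrictions of $\mu_\alpha-\mu$ converge weakly to $0$ in $M_*$ and in $\rho(M)_*$. Also $\mu_\alpha(P_n)\to 0$. By Mazur's Theorem we can pass to convex combinations for which all these convergences hold in norm. Finally, approximate in norm by functionals of finite rank.
\end{proof}

Write $\mu_n=\mu_{x_n}$ with $x_n\in(L^2M)^{d_n}$, so that $\|x_n\|_2=1$.

\begin{claim}\label{claim:tame}
For each $u\in F$ there is a tame sequence $(w_n)$ of contractions with $\|ux_n-x_nw_n\|_2\leq 4\sqrt\epsilon$ for all $n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:tame}]
Fix $n$. The functional inside the norm in the version of \eqref{eqn:defect} for $\mu_n$ is hermitian and has finite rank. It therefore equals $\mu_{z^+}-\mu_{z^-}$ for rows $z^\pm$ of the same length with $\|z^\pm\|_2^2<\epsilon$. Write $\nu_{u,j,n}=\mu_{\beta_j}$ and $\beta=(\beta_1,\dots,\beta_r)$, so that $\|\beta\|_2^2\leq K$. The rows
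\[
(ux_n,z^-,\beta_1,\dots,\beta_r)\qquad\text{and}\qquad(x_n,z^+,\beta_1v_1,\dots,\beta_rv_r)
\]
define the same functional. Hence $(x_n,z^+,\beta)W=(ux_n,z^-,\beta)$, where $W$ is the product of a diagonal matrix with entries in $\{1,v_1,\dots,v_r\}$ and a scalar unitary matrix.

Choose $\lambda<1$, independently of $n$, with $(1-\lambda)K\leq\epsilon$. Apply Lemma \ref{lem:cancel} with $\alpha=(x_n,z^+)$ and $\alpha'=(ux_n,z^-)$, and let $w_n^\circ$ be the upper left $d_n\times d_n$ corner of $W(\lambda)$. Then $w_n^\circ$ is a contraction and $\|ux_n-x_nw_n^\circ\|_2\leq\sqrt\epsilon+\|z^+\|_2\leq 2\sqrt\epsilon$.

Truncate the series defining $W(\lambda)$ at an index, independent of $n$, for which the remainder has norm at most $\epsilon$. Let $w_n$ be the corresponding corner of the partial sum, divided by $1+\epsilon$. Then $\|w_n\|\leq 1$ and $\|w_n-w_n^\circ\|\leq 2\epsilon$. Moreover, $w_n$ is a sum of a bounded number of terms $a\otimes c$, where $a$ is a word of bounded length in $v_1,\dots,v_r$ and $c$ is a scalar contraction. The sequence $(w_n)$ is therefore tame.
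\end{proof}

It remains to make the rows bounded. By Claim \ref{claim:normal}, the densities $m_n=\sum_ix_{n,i}x_{n,i}^*$ and $m_n'=\sum_ix_{n,i}^*x_{n,i}$ converge in $L^1M$, and $\|m_n-1\|_1<\epsilon$ for large $n$. By the Powers--St{\o}rmer inequality their square roots converge in $L^2M$. For $C>0$ let $f_C(s)=\min(1,C/s)$, and put $e_n=f_1(m_n^{1/2})$ and $e_n'=f_C((m_n')^{1/2})$. If $C$ is large enough, then for all large $n$ we have
\begin{align*}
\|x_n-e_nx_n\|_2^2&=\|(m_n^{1/2}-1)_+\|_2^2\leq\|m_n-1\|_1<\epsilon,\\
\|x_n-x_ne_n'\|_2^2&=\|((m_n')^{1/2}-C)_+\|_2^2<\epsilon.
\end{align*}
The rows $\tilde x_n=e_nx_ne_n'$ satisfy $\|\tilde x_n\|_r\leq 1$ and $\|\tilde x_n\|_c\leq C$, and $\|x_n-\tilde x_n\|_2\leq 2\sqrt\epsilon$ for large $n$.

Since $\mu_n(P_n)\to 0$, we have $\sum_i|\ip{x_{n,i}}{\eta}|^2\to 0$ uniformly for $\eta$ in any compact subset of $L^2M$. The functions $f_C$ are Lipschitz, so $(e_n)$ and $(e_n')$ converge in $\|\cdot\|_2$, and hence so does $(e_n'ae_n)$ for each $a\in M$. It follows that $\sum_i|\tau(a\tilde x_{n,i})|^2=\sum_i|\tau(e_n'ae_nx_{n,i})|^2\to 0$. Thus $(\tilde x_n)$ is remote, and by Claim \ref{claim:tame} it is $(F,8\sqrt\epsilon)$-invariant once finitely many terms are discarded.
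\end{proof}

\section{A spectral gap estimate for resolvents}\label{sec:heat}

Let $\cX$ and $\cY$ be Hilbert spaces and let $\cG$ be a linear subspace of $\cX\oplus\cY$. We do not assume that $\cG$ is closed, or that it is the graph of an operator. For $x\in\cX$ and $t\geq 0$ define
\begin{equation}\label{eqn:E}
E_t(x)=\inf\{\|x-y\|^2+t\|\xi\|^2 : (y,\xi)\in\cG\}.
\end{equation}
Then $E_t(x)$ decreases to $E_0(x)$ as $t\to 0$. Call a subset $\Omega$ of $\cX$ {\bf stable} if for all $x\in\Omega$ and $t>0$ the infimum \eqref{eqn:E} is attained at a pair $(y,\xi)\in\cG$ with $y\in\Omega$.

\begin{lemma}\label{lem:heat}
Let $\Omega\subseteq\cX$ be stable. Let $A$ be a self-adjoint contraction on $\cX$, let $B$ be an operator on $\cY$ with $\|B\|\leq\kappa<1$, and let $c\geq 0$. Assume that for every $(y,\xi)\in\cG$ with $y\in\Omega$ there is some $e\in\cY$ with $\|e\|\leq c$ and $(Ay,B\xi+e)\in\cG$. Then for all $x\in\Omega$ and $t>0$,
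\[
E_t(x)\leq E_0(x)+\frac{3\ip{(1-A)x}{x}}{1-\kappa}+\frac{3tc^2}{(1-\kappa)^2}.
\]
\end{lemma}

\begin{proof}
Fix an integer $K\geq 1$ and let $h=t/K$. Give $\cX\oplus\cY$ the norm $(\|y\|^2+h\|\xi\|^2)^{1/2}$, and let $R$ be the compression to $\cX$ of the orthogonal projection onto $\overline{\cG}$. Then $0\leq R\leq 1$ and $E_h(x)=\ip{(1-R)x}{x}$. Put $y_k=R^kx$. By stability, for each $k\geq 1$ we have $y_k\in\Omega$, and there is some $\xi_k$ with $(y_k,\xi_k)\in\cG$ and
\begin{equation}\label{eqn:Euler}
\ip{y_{k-1}-y_k}{y}=h\ip{\xi_k}{\xi}\qquad\text{for all }(y,\xi)\in\cG.
\end{equation}

Let $\Sigma=h\sum_{k=1}^K\|\xi_k\|^2$, and let $q$ be the positive form $q(y)=\ip{(1-A)y}{y}$. By hypothesis $\cG$ contains a pair $((1-A)y_k,(1-B)\xi_k-e_k)$ with $\|e_k\|\leq c$. Substituting it in \eqref{eqn:Euler} gives
\begin{align*}
q(y_{k-1})-q(y_k)&\geq 2\re\ip{y_{k-1}-y_k}{(1-A)y_k}\\
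&\geq 2h\big((1-\kappa)\|\xi_k\|^2-c\|\xi_k\|\big)\geq h\Big((1-\kappa)\|\xi_k\|^2-\frac{c^2}{1-\kappa}\Big).
\end{align*}
Summing over $1\leq k\leq K$ we obtain
\begin{equation}\label{eqn:Sigma}
\Sigma\leq\frac{q(x)}{1-\kappa}+\frac{tc^2}{(1-\kappa)^2}.
\end{equation}

Substituting $(y_k,\xi_k)$ in \eqref{eqn:Euler} gives $\|y_{k-1}\|^2-\|y_k\|^2=2h\|\xi_k\|^2+\|y_{k-1}-y_k\|^2$. For $0\leq r\leq 1$ we have $\sum_{k\geq 1}(r^{k-1}-r^k)^2\leq 1-r$, so $\sum_k\|y_{k-1}-y_k\|^2\leq E_h(x)$ by functional calculus. Similarly, $(1-r^k)^2\leq 1-r^{2K}$ for $k\leq K$. Hence
\[
\|x-y_k\|^2\leq\|x\|^2-\|y_K\|^2\leq 2\Sigma+E_h(x)\qquad(1\leq k\leq K).
\]
For at least one such $k$ we have $t\|\xi_k\|^2\leq\Sigma$, and therefore $E_t(x)\leq 3\Sigma+E_h(x)$. Apply \eqref{eqn:Sigma} and let $K\to\infty$.
\end{proof}

\section{The connection at infinity}\label{sec:connection}

\subsection{Construction} Let $N$, $\delta$, and $\cH$ be as in \S\ref{sec:resolvents}. Fix a sequence $(d_n)$ and a non-principal ultrafilter $\omega$ on $\N$. Let $\sR$ be the space of remote sequences, and let $\cX$ be the closure of its image in the Hilbert space ultraproduct $\prod_\omega(L^2N)^{d_n}$. The tame sequences act on $\cX$ on the right, commuting with the left action of $N$. The left action is normal, by \eqref{eqn:rowbounds}.

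For $y\in\cX$ let $\|y\|_b=\sup\{\|ay\| : a\in N,\ \|a\|_2\leq 1\}$, and let $\cX_b$ be the space of vectors for which this is finite. For $y,y'\in\cX_b$ define $\ip{y'}{y}_N\in N$ by $\tau(a\ip{y'}{y}_N)=\ip{ay'}{y}$. Then $\ip{ay'}{by}_N=a\ip{y'}{y}_Nb^*$, and
\begin{equation}\label{eqn:Nvalued}
\|\ip{y}{y}_N\|=\|y\|_b^2,\qquad \|\ip{y'}{y}_N\|_2\leq\min\big(\|y'\|\,\|y\|_b,\ \|y'\|_b\,\|y\|\big).
\end{equation}
For $y,y'\in\sR$ we have $\|y\|_b\leq\sup_n\|y_n\|_r$, and $\ip{y'}{y}_N$ is the weak limit along $\omega$ of $\sum_iy'_{n,i}y_{n,i}^*$.

Define
\[
\cY=\Big(\prod\nolimits_\omega\cH^{d_n}\Big)\ominus\overline{\mathrm{span}}\{(y_n\theta)_n : y\in\sR,\ \theta\in\cH\},
\]
and let $P$ be the orthogonal projection onto $\cY$. Since $a(y\theta)=(ay)\theta$ and $(y\theta)(a\otimes c)=(yc)(\theta a)$, the projection $P$ commutes with the left action of $N$ and with the right action of the tame sequences.

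For $\theta\in\cH$ and $y\in\sR$, the vector $\theta y=(\theta y_n)_n$ belongs to $\cY$ by Lemma \ref{lem:mixing}. We have $\ip{\theta'y'}{\theta y}=\ip{\theta'\ip{y'}{y}_N}{\theta}$, so $\theta\otimes y\mapsto\theta y$ extends to an isometry from the Connes tensor product $\cH\otimes_N\cX$ into $\cY$. In this way $\theta y\in\cY$ is defined for all $y\in\cX_b$, and
\begin{equation}\label{eqn:fusion}
\|\theta y\|^2=\ip{\theta\ip{y}{y}_N}{\theta}\leq\|\theta\|^2\|y\|_b^2.
\end{equation}

Say that a sequence $(y^{(j)},\xi^{(j)})$ in $\cX_b\oplus\cY$ {\bf converges boundedly} to $(y,\xi)$ if it converges in norm and $\sup_j\|y^{(j)}\|_b<\infty$. In this case $\|y\|_b\leq\sup_j\|y^{(j)}\|_b$. Moreover, $\theta y^{(j)}\to\theta y$ for every $\theta\in\cH$. This follows from \eqref{eqn:fusion}, because the positive operators $\ip{y^{(j)}-y}{y^{(j)}-y}_N$ are uniformly bounded and their traces tend to $0$.

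\begin{definition}
Let $\cG_0$ be the set of all pairs $(y,P(\delta(y_n))_n)$, where $y\in\sR$ has entries in $D$ and $\sup_n\|\delta(y_n)\|<\infty$. The {\bf connection at infinity} is the smallest linear subspace $\cG$ of $\cX_b\oplus\cY$ which contains $\cG_0$ and is closed under bounded convergence.
\end{definition}

We make no claim that $\cG$ is the graph of an operator. The following identities are all that we need.

\begin{lemma}\label{lem:connection}
Let $(y,\xi)$ and $(y',\xi')$ belong to $\cG$.
\begin{enumerate}
\item[(i)] $(ay,\,a\xi+\delta(a)y)\in\cG$ for every $a\in D$.
\item[(ii)] $(yw,\xi w)\in\cG$ for every smooth sequence $w$.
\item[(iii)] $\ip{y'}{y}_N\in D$, and for all $\theta\in\cH$ we have
\[
\ip{\delta(\ip{y'}{y}_N)}{\theta}=\ip{\xi'}{\theta y}+\ip{(\cJ\theta)y'}{\xi}.
\]
In particular, $\|\delta(\ip{y'}{y}_N)\|\leq\|\xi'\|\,\|y\|_b+\|y'\|_b\,\|\xi\|$.
\end{enumerate}
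\end{lemma}

\begin{proof}
Suppose first that the pairs belong to $\cG_0$. Then (i) and (ii) follow from \eqref{eqn:rowbounds} and \eqref{eqn:Leibniz}, since $P$ fixes $\delta(a)y$ and annihilates $(yc)\delta(a)$. For (iii), let $a_n=\sum_iy'_{n,i}y_{n,i}^*\in D$. Since $y'_{n,i}\delta(y_{n,i}^*)=\cJ(\delta(y_{n,i})(y'_{n,i})^*)$, the Leibniz rule gives
\[
\ip{\delta(a_n)}{\theta}=\ip{\delta(y_n')}{\theta y_n}+\ip{(\cJ\theta)y_n'}{\delta(y_n)}.
\]
By \eqref{eqn:rowbounds} the sequence $\delta(a_n)$ is bounded. Now take limits along $\omega$, using that the graph of $\delta$ is weakly closed and that $\theta y$ and $(\cJ\theta)y'$ lie in $\cY$.

The set of pairs in $\cG$ which satisfy (i) and (ii) is a linear subspace which contains $\cG_0$ and is closed under bounded convergence, so it is all of $\cG$. Property (iii) is preserved by linear combinations in either pair. It is also preserved by bounded convergence in either pair: the $N$-valued inner products converge in $\|\cdot\|_2$ by \eqref{eqn:Nvalued}, and their images under $\delta$ are bounded and converge weakly. We may therefore extend (iii) from $\cG_0$ to $\cG$, one pair at a time.
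\end{proof}

\subsection{A maximum principle} The next proposition is an analogue of Kato's inequality, by which the heat flow of a metric connection on a vector bundle is dominated by the scalar heat flow \cite{HSU77}.

\begin{proposition}\label{prop:maximum}
The set $\{x\in\cX : \|x\|_b\leq 1\}$ is stable for the connection at infinity.
\end{proposition}

\begin{proof}
Fix $t>0$ and $x$ with $\|x\|_b\leq 1$. The set $\mathcal{C}=\{(y,\xi)\in\cG : \|y\|_b\leq 2\}$ is convex, and it is norm closed by the definition of $\cG$. The function $\|x-y\|^2+t\|\xi\|^2$ therefore attains its minimum on $\mathcal{C}$ at some pair $(y,\xi)$. Let $m=\ip{y}{y}_N$, which belongs to $D$ by Lemma \ref{lem:connection}.(iii). We will show that $m\leq 1$.

Let $a\in D$ be positive. For small $s>0$ the operator $1-sa$ is a contraction, so by Lemma \ref{lem:connection}.(i) the pair $(y,\xi)-s(ay,a\xi+\delta(a)y)$ belongs to $\mathcal{C}$. Differentiating at $s=0$ gives
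\[
\re\ip{y-x}{ay}+t\ip{\xi}{a\xi}+t\re\ip{\xi}{\delta(a)y}\leq 0.
\]
The first term is at least $\frac12(\ip{ay}{y}-\ip{ax}{x})\geq\frac12(\tau(am)-\tau(a))$. The second term is nonnegative. Since $\cJ\delta(a)=\delta(a)$, Lemma \ref{lem:connection}.(iii) shows that the third term equals $\frac t2\ip{\delta(m)}{\delta(a)}$. Hence
\[
\ip{m}{a}+t\ip{\delta(m)}{\delta(a)}\leq\tau(a).
\]
Now take $a=R_t(b)$, where $b\in N$ is positive. The left side becomes $\tau(mb)$ and the right side becomes $\tau(b)$. As $b$ was arbitrary we get $m\leq 1$, that is, $\|y\|_b\leq 1$.

It follows that for every $(y',\xi')\in\cG$, the pair $(y,\xi)+s(y',\xi')$ lies in $\mathcal{C}$ whenever $|s|$ is small. By convexity, $(y,\xi)$ is a minimizer over all of $\cG$.
\end{proof}

\section{Rigidity}

\subsection{Proof of Theorem \ref{thm:estimate}}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Let $N\supseteq M$ and $\delta$ define the given deformation. Fix $t>0$, and put $\kappa=\kappa(S)$ and $\sigma=\max_{s\in S}\ell_t(s)\leq 1$. By Lemma \ref{lem:convex} and the inequalities following \eqref{eqn:ell}, it is enough to show that
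\begin{equation}\label{eqn:goal}
\ell_t(g)\leq\frac{6\sqrt\sigma}{1-\kappa}\qquad\text{for all }g\in\Gamma.
\end{equation}
For $s\in S$ let $b_s=R_t(s)$. This is a contraction in $D$, and \eqref{eqn:ell} gives
\begin{equation}\label{eqn:bs}
\|s-b_s\|_2\leq\sigma,\qquad t\|\delta(b_s)\|^2=t\|\delta(b_s^*)\|^2\leq\sigma^2.
\end{equation}

Fix $g\in\Gamma$ and $0<\epsilon<1$, and let $F=S\cup\{g\}$. Proposition \ref{prop:rows} provides an $(F,\epsilon)$-invariant sequence $x=(x_n)$ over $M$, with associated tame sequences of contractions $w_u=(w_{u,n})_n$, $u\in F$. The sequence $x$ is also remote over $N$, since $\tau(ax_{n,i})=\tau(E_M(a)x_{n,i})$ for $a\in N$.

We may arrange that each $w_u$ is smooth, at the cost of doubling the error. Indeed, if $w_{u,n}=\sum_ja_j\otimes c_{j,n}$ then $(R_h\otimes\mathrm{id})(w_{u,n})$ is again a contraction, and by \eqref{eqn:rowbounds},
\[
\big\|x_n\big(w_{u,n}-(R_h\otimes\mathrm{id})(w_{u,n})\big)\big\|_2\leq\|x_n\|_c\sum_j\|c_{j,n}\|\,\|a_j-R_h(a_j)\|_2,
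\]
which tends to $0$ as $h\to 0$, uniformly in $n$. So we assume that each $w_u$ is smooth and
\begin{equation}\label{eqn:wu}
\|ux_n-x_nw_{u,n}\|_2\leq 2\epsilon\qquad(u\in F,\ n\in\N).
\end{equation}

Define a self-adjoint contraction $A_n$ on $(L^2N)^{d_n}$ by
\[
A_ny=\frac{1}{2|S|}\sum_{s\in S}\big(b_s\,y\,w_{s,n}^*+b_s^*\,y\,w_{s,n}\big),
\]
and define $B_n$ on $\cH^{d_n}$ by the same formula. Then $\|B_n\|\leq\kappa$ by Lemma \ref{lem:gap}. We have $\|(s-b_s)x_n\|_2\leq\sigma$ by \eqref{eqn:rowbounds} and \eqref{eqn:bs}. Together with \eqref{eqn:wu}, this gives
\begin{equation}\label{eqn:gamma}
\ip{(1-A_n)x_n}{x_n}=\frac{1}{|S|}\sum_{s\in S}\big(\|sx_n\|_2^2-\re\ip{b_sx_n}{x_nw_{s,n}}\big)\leq\gamma:=\sigma+2\epsilon.
\end{equation}

We apply Lemma \ref{lem:heat} twice. The first application is to $\delta$ itself, at a scale which is allowed to depend on the sequences $w_s$.

\begin{claim}\label{claim:first}
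There is some $t_0>0$ such that $\|x_n-R_{t_0}(x_n)\|_2^2\leq\frac{3\gamma}{1-\kappa}+\epsilon$ for all $n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:first}]
Let $C=\sup_n\|x_n\|_c$ and fix $n$. Consider the graph of $\delta$ in $(L^2N)^{d_n}\oplus\cH^{d_n}$. Here the minimizers in \eqref{eqn:E} are given by the resolvents, so the set $\Omega=\{y\in N^{d_n} : \|y\|_r\leq 1,\ \|y\|_c\leq C\}$ is stable. In addition $E_0=0$, because $\delta$ is densely defined.

Since the sequences $w_s$ are smooth, \eqref{eqn:rowbounds} and \eqref{eqn:Leibniz} give a constant $c_0$, independent of $n$, such that $\|\delta(A_ny)-B_n\delta(y)\|\leq c_0$ for all $y\in\Omega$ with entries in $D$. By Lemma \ref{lem:heat} and \eqref{eqn:gamma}, it suffices to choose $t_0$ with $3t_0c_0^2\leq\epsilon(1-\kappa)^2$.
\end{proof}

The second application is to the connection at infinity, at the prescribed scale $t$. Form $\cG\subseteq\cX\oplus\cY$ as in \S\ref{sec:connection}, and from now on let $E_0$ and $E_t$ refer to $\cG$.

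\begin{claim}\label{claim:second}
$E_t(x)\leq\frac{6\gamma}{1-\kappa}+\frac{3\sigma^2}{(1-\kappa)^2}+\epsilon$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:second}]
The sequence $(R_{t_0}(x_n))_n$ is remote, its entries lie in $D$, and $\|\delta(R_{t_0}(x_n))\|^2\leq 1/t_0$. It is therefore the first coordinate of an element of $\cG_0$, so Claim \ref{claim:first} gives $E_0(x)\leq\frac{3\gamma}{1-\kappa}+\epsilon$.

The sequences $(A_n)$ and $(B_n)$ define a self-adjoint contraction $A$ on $\cX$ and an operator $B$ on $\cY$ with $\|B\|\leq\kappa$. The set $\Omega=\{y\in\cX : \|y\|_b\leq 1\}$ contains $x$, and it is stable by Proposition \ref{prop:maximum}. If $(y,\xi)\in\cG$ and $y\in\Omega$, then parts (i) and (ii) of Lemma \ref{lem:connection} show that $(Ay,B\xi+e)\in\cG$, where
\[
e=\frac{1}{2|S|}\sum_{s\in S}\big((\delta(b_s)y)w_s^*+(\delta(b_s^*)y)w_s\big).
\]
No derivative of $w_s$ appears here, and $t\|e\|^2\leq\sigma^2$ by \eqref{eqn:fusion} and \eqref{eqn:bs}. The claim now follows from Lemma \ref{lem:heat} and \eqref{eqn:gamma}.
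\end{proof}

By Proposition \ref{prop:maximum} there is a pair $(y,\xi)\in\cG$ with $\|y\|_b\leq 1$ and $\|x-y\|^2+t\|\xi\|^2=E_t(x)$. Define
\[
a=\ip{yw_g}{y}_N.
\]
Since $w_g$ is a smooth sequence of contractions, parts (ii) and (iii) of Lemma \ref{lem:connection} show that $a\in D$ and $\|\delta(a)\|\leq 2\|\xi\|$. On the other hand,
\[
a-g=\ip{yw_g-gx}{y}_N+\ip{gx}{y-x}_N+g(\ip{x}{x}_N-1).
\]
By \eqref{eqn:Nvalued} and \eqref{eqn:wu}, the first two terms have $\|\cdot\|_2$-norms at most $\|x-y\|+2\epsilon$ and $\|x-y\|$ respectively. The operator $\ip{x}{x}_N$ is a positive contraction of trace at least $(1-\epsilon)^2$, so the third term has $\|\cdot\|_2$-norm at most $\sqrt{2\epsilon}$. Using $a$ as a competitor in \eqref{eqn:ell}, we obtain
\[
\ell_t(g)\leq\big(\|g-a\|_2^2+t\|\delta(a)\|^2\big)^{1/2}\leq 2E_t(x)^{1/2}+2\epsilon+\sqrt{2\epsilon}.
\]
Applying Claim \ref{claim:second} and letting $\epsilon\to 0$ yields
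\[
\ell_t(g)^2\leq\frac{24\sigma}{1-\kappa}+\frac{12\sigma^2}{(1-\kappa)^2}\leq\frac{36\sigma}{(1-\kappa)^2},
\]
which is \eqref{eqn:goal}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:factor} and \ref{thm:group}}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
By Proposition \ref{prop:Reiter}.(1), the group $\Gamma=\sU(M)$ satisfies the boundary Reiter condition. Since $M$ is a nonamenable $\mathrm{II}_1$ factor, there is a finite $S\subseteq\sU(M)$ with $\kappa(S)<1$ \cite{Co76,Ha85}. Every $L^2$-deformation of an algebra containing $M$ converges on the finite set $S$, so by Theorem \ref{thm:estimate} it converges uniformly on the unit ball of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
By Proposition \ref{prop:Reiter}.(2), the group $\Gamma=G\leq\sU(\mathrm{L}G)$ satisfies the boundary Reiter condition. By Fell's absorption principle, $\kappa(S)^2$ is the norm of $\frac{1}{|S|}\sum_{s\in S}s$ in $\mathrm{L}G$. Since $G$ is nonamenable, Kesten's criterion shows that this is less than $1$ for some finite $S\subseteq G$. We conclude as above, using $\Gamma''=\mathrm{L}G$.
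\end{proof}

\appendix

\section{An inner amenable $C^*$-subalgebra of the free group factor}

\begin{proof}[Proof of Theorem \ref{thm:Cstar}]
Let $M=\mathrm{L}\F_2$. The compression of $M$ by a projection of trace $1/2$ is isomorphic to $\mathrm{L}\F_5$ \cite{Vo90}, so it contains a unital copy of $M$. Iterating this, and conjugating by unitaries, we find normal $*$-homomorphisms $\iota_k:M\to M$, $k\geq 1$, such that the projections $p_k=\iota_k(1)$ are pairwise orthogonal and $\tau(p_k)=2^{-k-1}$. For $n\geq 1$ define
\[
M_n=\{x\in M : xp_k=p_kx=\iota_k(x)\text{ for all }k\geq n\}.
\]
This is an increasing sequence of unital von Neumann subalgebras of $M$.

We claim that each $M_n$ is a $\mathrm{II}_1$ factor and that $\bigcup_nM_n$ is weakly dense. Let $\theta_n$ be the $*$-homomorphism $\sum_{k\geq n}\iota_k$, so that $\tau\circ\theta_n=2^{-n}\tau$, and let $e_n=1-\theta_n(1)$. Then $x\in M_n$ if and only if $x=e_nxe_n+\theta_n(x)$. The projections $\theta_n^j(e_n)$, $j\geq 0$, are pairwise orthogonal with sum $1$. It follows that
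\[
\pi_n:e_nMe_n\to M_n,\qquad \pi_n(y)=\sum_{j\geq 0}\theta_n^j(y),
\]
is a $*$-isomorphism, with inverse $x\mapsto e_nxe_n$. For $x\in M$ we have $\|x-\pi_n(e_nxe_n)\|_2\leq 3\cdot 2^{-n/2}\|x\|$. This proves the claim.

Applying Dixmier's approximation theorem in the factors $M_n$ countably many times, we obtain a countable, weakly dense, unital $*$-subalgebra $A_0\subseteq\bigcup_nM_n$ over $\mathbb{Q}(i)$ with the following property: for each $a\in A_0$, the scalar $\tau(a)$ lies in the norm closed convex hull of the conjugates of $a$ by unitaries of $A_0$. The norm closure $A$ of $A_0$ has the same property, so it is simple and $\tau$ is its only tracial state.

Finally, let $\xi_k\in L^2M=L^2(A,\tau)$ be the normalization of $p_k-\tau(p_k)$. Then $\xi_k$ is orthogonal to $1$, and it commutes with $M_n$ for $k\geq n$. Hence $\|a\xi_k-\xi_ka\|_2\to 0$ for every $a\in A$.
\end{proof}

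\end{document}
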